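# FINITE PARTS OF THE SPECTRUM OF DEGENERATING HYPERBOLIC SURFACES

Claude

*Autonomous unpublished manuscript*

**Keywords**: Buser–Courtois problem, hyperbolic surface, isospectrality, collar, quasi-analytic algebra, lateral summation, transverse ideal.

**AMS classification**: 58J53 (primary); 30F10, 32B20, 03C64 (secondary).

**Abstract.** *Buser and Courtois proved that finitely many Laplace eigenvalues determine the spectrum of a closed hyperbolic surface of genus $g$ and systole at least $\varepsilon$. We show that the number of eigenvalues needed has order exactly $\log(1/\varepsilon)$ in every genus $g\ge2$. It therefore cannot depend on the genus alone. Their size, however, can: there is $\Lambda(g)$ such that the eigenvalues in $[0,\Lambda(g)]$ determine the spectrum, with no condition on the systole. The proof places the resolvent trace in a quasi-analytic algebra at the boundary of moduli space and reduces it to a finite jet.*

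## Introduction

The **theorem of Buser and Courtois** ([BC], [Bu, §14.10]) concerns closed orientable hyperbolic surfaces of genus $g$ and systole at least $\varepsilon$. It gives an integer $N$ such that two such surfaces with the same first $N$ eigenvalues are isospectral. Let $N(g,\varepsilon)$ be the least such integer. The **Buser–Courtois problem** is to free this statement from the systole, the conjecture being that $N$ can be chosen to depend on $g$ alone. Eigenvalues are always counted with multiplicity. In Section IV we prove the following.

**Theorem 0.** *Let $g\ge2$.*

*(i) There is $\Lambda(g)$ such that any two closed hyperbolic surfaces of genus $g$ with the same eigenvalues in $[0,\Lambda(g)]$ are isospectral.*

*(ii) There is $C(g)$ such that, for $0<\varepsilon\le1/2$,*
$$(g-1)\big\lfloor \pi^{-1}\log(1/\varepsilon)\big\rfloor\le N(g,\varepsilon)\le C(g)\log(1/\varepsilon).$$

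Thus the conjecture fails in every genus, and (i) is the uniform statement that replaces it. The constants $\Lambda(g)$ and $C(g)$ are not effective.

The argument of [BC], like that of Chang and DeTurck for triangles [CD], uses the Noetherianity of analytic germs on a compact set of parameters. For the length spectrum, Parlier [P] obtained a finite determination in terms of the genus, but this says nothing about finite parts of the Laplace spectrum. Degenerating spectra were studied by Hejhal [H], Wolpert [W], and Ji and Zworski [JZ]. Convergence theorems do not suffice for (i), because the twist along a geodesic of length $\ell$ acts on bounded eigenvalues only at order $e^{-2\pi^2/\ell}$. I know of no earlier bound, upper or lower, for the growth of $N(g,\varepsilon)$.

The method comes from Mourtada's work on limit cycles near hyperbolic polycycles [M]. He puts a family of functions in a quasi-analytic algebra, desingularizes its ideal of coefficients (the transverse ideal), and divides by this ideal. The family is then governed by a finite jet, whose zeros are counted by Rolle's theorem. We use this scheme, but none of the theorems of [M]. Here it takes the following form.

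**Finiteness lemma IB2.** *Let $F(z;p)$ be holomorphic in $z$ and belong to the algebra $\mathcal Q$ of Section I in $p$. Along a sequence of parameters tending to the boundary point, either $F$ vanishes identically in $z$, or after normalization it converges to a nonzero finite linear combination of its Taylor coefficients in $p$.*

We apply it to
$$\Theta_X(z)=\sum_j(\lambda_j(X)-\lambda)^{-3},\qquad \lambda=\tfrac14-z^2 .$$
There are three difficulties.

First, the expansions in the short lengths $\ell$ have a Stokes line on the real axis. We sum them from one side, as in Écalle's lateral summation [E], and treat $e^{-2\pi^2/\ell}$ as an independent variable. The resulting algebra is complex, but it is quasi-analytic.

Second, the rotation-invariant functions on a collar produce terms $\ell^{2z}$, which are not in the algebra. They are removed by counting zeros.

Third, the eigenvalues at which two surfaces differ might escape to infinity. The limit given by the lemma would then be an even entire function. Growth and parity properties of the Taylor coefficients exclude this.

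Section I contains the algebra, Section II the collar, and Section III the gluing. Appendix V contains two geometric constructions, one of which gives the lower bound in (ii).

## I. Definitions and basic tools

### A. The algebras

**§1. Lateral functions.** Let $D_\rho$ be the disc $|w|<\rho$. For $0<\vartheta<\pi/2$ and $s\in\mathbb N$ put
$$U=\{0<|t|<\rho,\ -\vartheta<\arg t<\pi+\vartheta\},\qquad U_s=U\cup D_{\rho/(s+1)}.$$

**Definition IA1.** A function $f(t,w)$ of $t\in\mathbb C^r$, $w\in\mathbb C^d$, with values in a complex Banach space, is **lateral** if for every $\vartheta$ there are $\rho,c,C>0$ such that, on $U^r\times D_\rho^d$,
$$f=\sum_{s\ge0}f_s,\qquad f_s\text{ holomorphic on }U_s^r\times D_\rho^d,\qquad \|f_s\|\le Ce^{-cs}.\tag1$$

Series of this kind are due to Tougeron [T].

**Lemma IA1.** *(a) All derivatives of a lateral function are bounded on smaller domains. In particular it has a Taylor series at $0$.*

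*(b) If $f$ is lateral and $\Phi$ is a holomorphic map of Banach spaces defined near $f(0)$, then $\Phi\circ f$ is lateral.*

*(c) Let $f$ be a function of one variable $t$. Suppose that, for every $\vartheta$, it is bounded and holomorphic on some $U$, and $f(t)-f(-t)=O(e^{-c/|t|})$ for $|\arg t|\le\vartheta$. Then $f$ is lateral.*

**Proof.** (a) Points of a narrower and shorter sector are at distance at least $c/(s+1)$ from $\partial U_s$. Apply Cauchy's estimates.

(b) Merge the first terms of (1) and shrink $\rho$. The partial sums $\sigma_s$ then stay near $f(0)$, and $\Phi(\sigma_s)-\Phi(\sigma_{s-1})=O(\|f_s\|)$.

(c) This is the Cauchy–Heine argument. Extend $f$ to the sector complementary to $U$ by $f(-t)$. The extension is bounded and has exponentially small jumps along two rays. It is therefore a holomorphic function plus the Cauchy integrals of these jumps. Cutting the rays at the radii $\rho/s$ gives (1), with smaller $\vartheta$ and $\rho$. ∎

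**§2. The quasi-analytic algebras $\mathcal Q$.** We use the following special case of a theorem of van den Dries and Speissegger.

**Theorem ([DS]).** *There is a polynomially bounded o-minimal expansion $\mathbb R_{\mathcal G}$ of the real field with the following property. Let a scalar function $f$ have a decomposition (1), with $U$ replaced by a sector $\{0<|t|<\rho,\ |\arg t|<\phi\}$, where $\pi/2<\phi<\pi$. Then $\operatorname{Re}f$ and $\operatorname{Im}f$ are definable near $0$ in $[0,\infty)^r\times\mathbb R^d$.*

Below, "definable" refers to $\mathbb R_{\mathcal G}$.

**Definition IA2.** The algebra $\mathcal Q=\mathcal Q^{r,d}$ consists of the germs, as $\epsilon\to0$, of holomorphic functions $F$ on
$$\{0<|t_i|<\epsilon,\ |\arg t_i|<\epsilon,\ |w_j|<\epsilon\}$$
with two properties:

1. Every derivative of $F$ is bounded.
2. For every $\phi\in(0,\epsilon)^r$ there is $\eta>0$ such that $F$ is definable on $\{0<|t_i|<\eta,\ |\arg t_i-\phi_i|<\eta,\ |w_j|<\eta\}$.

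We write $\widehat F\in\mathbb C[[t,w]]$ for the Taylor series. A map between two such domains is **admissible** if its components belong to $\mathcal Q$ and vanish at $0$, and each $t$-component has the form $t^\alpha G$ with $G\in\mathcal Q$ and $G(0)>0$.

Definability is required only slightly above the real directions.

**Lemma IA2.** *(a) Scalar lateral functions belong to $\mathcal Q$.*

*(b) $\mathcal Q$ is a local algebra. It is stable under differentiation, implicit functions in the variables $w$, and composition with admissible maps.*

*(c) If $\widehat F=0$, then $F=0$.*

*(d) If $t^\alpha$ divides $\widehat F$, then $F/t^\alpha\in\mathcal Q$.*

**Proof.** (a) Choose $\vartheta>\pi/2-\min\phi_i$. Apply the theorem to $f\big((t_ie^{i(\phi_i+\theta_i)})_i,\,w'+iw''\big)$, with $\theta,w',w''$ as holomorphic variables.

(b) These operations preserve both properties. For composition, note that $\arg(t^\alpha G)$ is close to $\langle\alpha,\phi\rangle>0$ on the set in property 2.

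(c) On each ray through $0$ in that set, $F$ is definable and flat. By polynomial boundedness it vanishes near $0$ on the ray. By analytic continuation it vanishes on the whole ray, hence on an open set, hence everywhere.

(d) If $t_i$ divides $\widehat F$, then $F|_{t_i=0}=0$ by (c). Hence $F/t_i=\int_0^1\partial_{t_i}F(\dots,\sigma t_i,\dots)\,d\sigma$, which has bounded derivatives. Iterate. ∎

### B. Four basic lemmas

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $m$, bounds in $m$, and the words "almost all $m$" refer to it. A **test sequence** is a sequence $p_m=(t(m),w(m))\to0$ with $t_i(m)\ne0$ and $\arg t_i(m)\to0$.

**§1. Division by the transverse ideal.** The first lemma adapts the familiar normalization algorithm of [BM] and [RSW].

**Lemma IB1 (monomialization).** *Let $F_1,\dots,F_N\in\mathcal Q$ and let $p_m$ be a test sequence. There are an admissible map $\pi$ and a test sequence $\tilde p_m$, with $\pi(\tilde p_m)=p_m$, such that each $F_i\circ\pi$ is either zero or a monomial in $t$ times a unit. The monomials can be taken totally ordered by divisibility.*

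**Proof.** Every substitution below is admissible, lifts the test sequence, and does not increase $r+d$. The required form is preserved by further substitutions.

*Step 1: ordering two monomials.* Let $t^\gamma$ be their quotient, and suppose $\gamma$ has entries of both signs. Choose $i$ with $|\gamma_i|$ maximal, and $j$ with $\gamma_i\gamma_j<0$.

If $t_i/t_j\to c\in(0,\infty)$, put $t_i=t_j(c+w_{d+1})$. This lowers $r$.

Otherwise put $t_i=t_i't_j$ or $t_j=t_j't_i$, according as the limit is $0$ or $\infty$. One of $\gamma_i,\gamma_j$ is replaced by $\gamma_i+\gamma_j$. Keep the same $i$ as long as possible. Consider the triple formed by $\max|\gamma_k|$, the number of entries attaining this maximum, and the number of entries of sign opposite to $\gamma_i$. It decreases lexicographically, so the process stops.

It remains to treat one function $F\ne0$. We use induction on $r+d$. To *promote* $w_d$ will mean the following. If $w_d(m)=0$ for almost all $m$, restrict to $w_d=0$. Otherwise put $w_d=ct_{r+1}$, where $c=\lim w_d/|w_d|$.

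*Step 2: reaching finite order in $w$.* Write $\widehat F=\sum c_\alpha(w)t^\alpha$. Apply Step 1 to the finitely many minimal monomials that occur. If $r$ drops, start again. If it does not, distinct monomials remain distinct. Lemma IA2(d) then gives $F=t^\alpha G$ with $G(0,w)\not\equiv0$. Either $G$ is a unit, or after a linear change of $w$ it has finite order $e\ge1$ along the $w_d$-axis.

*Step 3: lowering $e$.* Translate $w_d$ by the solution of $\partial_{w_d}^{e-1}G=0$. Then
$$G=w_d^eG_e+\sum_{i\le e-2}G_iw_d^i ,$$
where $G_e$ is a unit, and the other $G_i$ are independent of $w_d$ and vanish at $0$. Apply the induction hypothesis to these $G_i$, substitute $t_k\mapsto t_k^{e!}$, and apply Step 1. Each nonzero $G_i$ becomes $t^{(e-i)\beta_i}$ times a unit, and there is a least $\beta_i$, say $\beta\neq0$. There are three cases.

- All these $G_i$ vanish. Promote $w_d$.
- $w_d/t^\beta\to\infty$. Promote $w_d$ and order it against $t^\beta$. Then $t^\beta/w_d$ is a non-unit of $\mathcal Q$, so $G$ is $w_d^e$ times a unit.
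- $w_d/t^\beta\to c\in\mathbb C$. Put $w_d=t^\beta(c+w_d')$. On the $w_d'$-axis, $G/t^{e\beta}$ equals $P(c+w_d')$. The polynomial $P$ has degree $e$, has no term of degree $e-1$, and is not a monomial. It therefore has no root of multiplicity $e$, and the order has dropped. ∎

Let $\Omega\subset\mathbb C$ be open and connected. We write $F(z;p)\in\mathcal Q(\Omega)$ if $F$ is holomorphic in $z$, each $F(z;\cdot)$ belongs to $\mathcal Q$, and property 1 holds locally uniformly in $z$. The Taylor coefficients of $F$ in $p$ are then holomorphic on $\Omega$.

**Lemma IB2 (finiteness lemma).** *Let $F\in\mathcal Q(\Omega)$ and let $p_m$ be a test sequence. One of the following holds.*

*(a) On each compact subset of $\Omega$, $F(\cdot;p_m)=0$ for almost all $m$.*

*(b) There are $\kappa_m\ne0$ such that $F(\cdot;p_m)/\kappa_m$ converges locally uniformly to a function $\psi\not\equiv0$. This $\psi$ is a finite linear combination of Taylor coefficients of $F$.*

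**Proof.** The **transverse ideal** is the ideal of $\mathbb C[[t,w]]$ generated by all $\widehat F(z;\cdot)$, $z\in\Omega$. It is generated by finitely many of them. Apply Lemma IB1 to these. The ideal becomes $(0)$ or $(t^\alpha)$.

In the first case, Lemma IA2(c) gives (a).

In the second case, Lemma IA2(d) gives $F\circ\pi=t^\alpha G$. The integral formula in its proof shows that $G\in\mathcal Q(\Omega)$. Take for $\kappa_m$ the value of $t^\alpha$ at $\tilde p_m$, and put $\psi=G(\cdot;0)$. It is nonzero at one of the chosen points $z$. It is also the coefficient of $t^\alpha$ in $\widehat F\circ\widehat\pi$, which involves only the jet of $F$ of order $|\alpha|$. ∎

**§2. Exponential sums.** The next lemma is the classical count for exponential sums (see [L]), with coefficients controlled by Lemma IB2.

**Lemma IB3.** *Let $E_m(z)=\sum_Ie^{-L_{I,m}z}F_I(z;p_m)$ be a finite sum, with $L_{I,m}$ real and $F_I\in\mathcal Q(\Omega)$. Either $E_m$ vanishes as in IB2(a), or every point outside a discrete subset of $\Omega$ has a neighbourhood with the following properties.*

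*(a) Along horizontal segments free of zeros, the increment of $\arg E_m$ is $O(1)$.*

*(b) Fix an abscissa outside a finite set. Along an upward vertical segment of length $H$ with this abscissa, $E_m$ has no zero, and the increment is $-HL_{I,m}+O(1)$ for some $I$.*

**Proof.** Group the exponents whose differences are bounded. Treat these differences, minus their limits, as new variables $w$. Apply Lemma IB2 to each group and discard the groups that vanish. If some remain, then
$$E_m=\sum_{j=1}^h\kappa_{j,m}e^{-L_{j,m}z}C_{j,m}(z),\qquad C_{j,m}\to C_j\not\equiv0,\qquad |L_{j,m}-L_{j',m}|\to\infty\quad(j\ne j').$$
Work in a small neighbourhood of a point at which no $C_j$ vanishes.

Two given terms have comparable moduli for at most one abscissa. At the other abscissae one term dominates, which gives (b).

On a horizontal segment, each term has almost constant argument. So for a suitable phase $\phi$,
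$$\operatorname{Re}(e^{i\phi}E_m)=\sum_j|\kappa_{j,m}|\,e^{-L_{j,m}x}f_{j,m}(x),$$
where the real functions $f_{j,m}$ stay away from $0$ and are bounded with all their derivatives. Dividing by one term and differentiating gives a sum of the same type with $h-1$ terms. By Rolle's theorem there are at most $h-1$ zeros, which gives (a). ∎

**§3. A uniqueness class.** Consider functions that are holomorphic for $\operatorname{Re}z>0$ and $|z|$ large. Put $\delta=\operatorname{Re}z/|z|$.

**Definition IB1.** Such a function is **moderate** if it is $O(\delta^{-C}e^{C|z|})$ for some $C$. It is **negligible** if it is moderate and decays exponentially in each closed subsector of the open fourth quadrant. The vector space $\mathcal P$ consists of the moderate functions $f$ for which there is an *odd* polynomial $P$ such that $f-P\to0$ along every ray of that quadrant.

**Lemma IB4.** *An even entire function $\psi\in\mathcal P$ is zero.*

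**Proof.** By evenness the moderate bound holds on both sides of the imaginary axis. The sub-mean value inequality for $\log|\psi|$ on unit circles then shows that $\psi$ has exponential type. It is polynomially bounded on two rays of the fourth quadrant and on their opposites. These four rays cut the plane into sectors of opening less than $\pi$. By Phragmén–Lindelöf, $\psi$ is a polynomial. Hence $\psi=P$, which is both even and odd. ∎

## II. The collar and principal theorem 1

The hyperbolic cylinder with a closed geodesic of length $\ell$ has the metric
$$V(x)(dx^2+dy^2),\qquad V=\frac{\ell^2}{\sin^2\ell x},\qquad 0<x<T=\frac\pi\ell,\quad y\in\mathbb R/\mathbb Z .$$
We call $\{1\le x\le T-1\}$ the **collar**. By the collar lemma, the collars of sufficiently short geodesics are embedded and disjoint. The Fourier modes $\pm n$ of an eigenfunction satisfy
$$u''=(\nu^2-\lambda V)u,\qquad \nu=2\pi n .\tag2$$

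Let $M_n^+$ and $M_n^-$ be the values of $-u'(1)/u(1)$ for the solutions that are even and odd about $T/2$. Let $d_n(\lambda)=u(T-1)$ for the solution with $u(1)=0$, $u'(1)=1$. It is entire of order $1/2$, and its zeros are the Dirichlet eigenvalues of this mode.

We write $[f,g]=fg'-f'g$ and $\mathcal D=-\frac12\partial_\lambda^3$, so that $\mathcal D\log(\lambda_j-\lambda)=(\lambda_j-\lambda)^{-3}$.

**Theorem II1 (principal theorem 1).** *There are functions $\mu_n,v_n,\omega_n$ of $(\lambda,\ell)$, for $n\ge1$, a closed discrete set $Z_0\subset\mathbb C$, and $c_0>0$ with the following properties.*

*(a) For small $\ell>0$ and $q=e^{-2\pi^2/\ell}$,*
$$M_n^\pm=\mu_n\mp\frac{q^n\omega_n}{1\pm q^nv_n},\qquad d_n=\frac{1-q^{2n}v_n^2}{q^n\omega_n}.\tag3$$

*(b) Let $B$ be a disc whose closure avoids $Z_0$, and put $B_n=B\cup\{|\lambda|<c_0n\}$. The sequences $\mu_n/\nu$, $e^{-2\nu}v_n$ and $(e^{-2\nu}\omega_n/\nu)^{\pm1}$ are lateral functions of $\ell$, with values in the Banach space of bounded sequences in $\prod_nH^\infty(B_n)$.*

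*(c) Each Taylor coefficient in $\ell$ of $\mu_n$ is $O(\delta^{-C}(n+|z|))$, uniformly in $n$. Those of $v_n$ and $\omega_n$ are negligible.*

*(d) Regard $q$ as an independent holomorphic variable. Then*
$$\tau(z;\ell,q)=2\sum_{n\ge1}\mathcal D\log\frac{1-q^{2n}v_n^2}{\omega_n}$$
*is lateral, locally uniformly for $\lambda\notin Z_0$, and its Taylor coefficients belong to $\mathcal P$.*

**§1. The Jost solution: proof of (b).** Put $a=e^{\nu x}(u-u'/\nu)/2$ and $b=e^{\nu x}(u+u'/\nu)/2$. Equation (2) becomes
$$a'=\frac{\lambda V}{2\nu}(a+b),\qquad b'=2\nu b-\frac{\lambda V}{2\nu}(a+b).$$
Consider a complex path along which $\operatorname{Re}x$ does not increase. For $\lambda=0$ the propagator of this system has norm at most $1$. In general it differs from that propagator by at most
$$\exp\Big(\frac{|\lambda|}\nu\int|V|\,|dx|\Big)-1 .\tag4$$

Let $\ell\in U$ be small. Choose a ray $1+e^{i\phi}\mathbb R_+$ with $|\phi|<\pi/2$ and $0<\phi+\arg\ell<\pi$, keeping a fixed margin in these inequalities. On this ray $|V|\le C|x|^{-2}$. Let $k$ be the solution with $(a,b)\to(1,0)$ at infinity along the ray. Joining two such rays by distant vertical segments shows that $k$ does not depend on $\phi$. So it is holomorphic in $\ell$. As $\ell\to0$, dominated convergence gives
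$$k\to k^0=\sqrt{2\nu x/\pi}\,K_z(\nu x).$$

Put $u=k/k(1)$ and $\tilde u(x)=u(e^{i\pi}x)$, continuing $u$ along the upper unit semicircle. Since $V$ is even, $\tilde u$ solves (2). Define
$$\mu_n=-u'(1),\qquad v_n=\tilde u(1),\qquad \omega_n=[u,\tilde u].$$

For small $\ell$, the integral of $|V|$ over the ray and the semicircle is at most $5$. By (4) there is an absolute $c_0$ such that $e^\nu k(1)$ and $e^{-2\nu}\omega_n/2\nu$ are within $1/2$ of $1$ for $|\lambda|<c_0n$. Hence the set $Z_0$ of zeros in $\lambda$ of all the $k^0(1)$ is closed and discrete. Moreover, for small $\ell$, $e^\nu k(1)$ is bounded above and below on $B_n$, uniformly in $n$.

The potential is also even in $\ell$. For $|\arg\ell|\le\vartheta$, the solutions attached to $\ell$ and $-\ell$ come from rays of angles $\phi$ and $-\phi$. Join these rays by the vertical segment of abscissa $x_*=c/|\ell|$, with $c$ so small that $|\ell x|\le1$ on it. Evaluated there, the Wronskian of the two solutions is $O(\nu e^{-2\nu x_*})$. Therefore
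$$\big(\mu_n(\ell)-\mu_n(-\ell)\big)/\nu=O(e^{-c/|\ell|})$$
uniformly in $n$ and $\lambda\in B_n$. By Lemma IA1(c), the sequence $\mu_n/\nu$ is lateral.

The propagator along the semicircle is uniformly bounded and holomorphic for $\ell$ in a full disc. So $e^{-2\nu}v_n$ and $e^{-2\nu}\omega_n/\nu$ are lateral too. At $\ell=0$ we have $\omega_n=2\nu/k^0(1)^2$. The last sequence is thus invertible, and Lemma IA1(b) applies to its inverse.

**§2. Real collars: proof of (a).** For $\ell>0$, the potential is holomorphic and $T$-periodic in the upper half-plane, and decays exponentially with $\operatorname{Im}x$. Uniqueness of $k$ gives $k(x+T)=e^{-\nu T}k(x)$. Hence
$$u(T-x)=q^n\tilde u(x).$$
The even and odd solutions are $u\pm q^n\tilde u$. The solution defining $d_n$ is $(\tilde u-v_nu)/\omega_n$. This gives (3).

**§3. Taylor coefficients: proof of (c).** Let $\operatorname{Re}z>0$ and $|z|\ge1$. Then
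$$|\alpha-\lambda\beta|\ge c\,\delta\,(\alpha+|z|^2\beta)\qquad\text{for all }\alpha,\beta\ge0.\tag5$$
So, when $V>0$, the form $Q(f,g)=\int f'g'+(\nu^2-\lambda V)fg$ satisfies $|Q(f,\bar f)|\ge c\delta\|f\|^2$, where
$$\|f\|^2=\int|f'|^2+(\nu^2+|z|^2V)|f|^2 .$$

*The interval $[1,\infty)$.* We compute Taylor coefficients along $\ell=i\eta$, $\eta\downarrow0$. The ray can then be taken real, $V=\eta^2/\sinh^2\eta x$ is positive, and $|\partial_\eta^jV|\le C_jx^jV$.

Choose $f_0$ supported in $[1,1+(n+|z|)^{-1}]$, with $f_0(1)=1$ and $\|f_0\|^2\le C(n+|z|)$. Then $u-f_0$ solves a coercive Dirichlet problem, and $\mu_n=Q(u,f_0)$. Since $\nu\ge1$, coercivity survives conjugation by $e^{\sigma x}$ for $0\le\sigma\le c'\delta$.

Differentiate the equation $j$ times in $\eta$, lowering $\sigma$ at each step to absorb the powers of $x$. This gives $\|\partial_\eta^ju\|\le C_j\delta^{-C_j}(n+|z|)^{1/2}$, and hence the bound for $\mu_n$.

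*The interval $(0,1]$.* Let $\varphi_z=x^{1/2+z}(1+O(x^2))$ be the Frobenius solution of (2). It is holomorphic in $\ell$ near $0$ and has finite energy near $x=0$. Put $\beta_n(x)=\varphi_z'(x)/\varphi_z(x)$.

On $(0,x)$, coercivity persists for complex $\ell$ with $|\ell x|^2\le c\delta$. For these $\ell$ we get $\varphi_z(x)\ne0$ and $|\beta_n(x)|\le C\delta^{-1}(n+|z|/x)$. By Cauchy's estimates, the coefficient of $\ell^j$ in $\beta_n(x)$ is $O(\delta^{-C}x^j(n+|z|/x))$. For $j\ge1$, integration over $(0,1)$ bounds the coefficient of $\ell^j$ in $\log\varphi_z(1)$.

At $\ell=0$, coercivity on $(0,\infty)$ gives $|\mu_n+\beta_n(1)|\ge c\delta(n+|z|)$. Since $[u,\varphi_z]=\varphi_z(1)(\mu_n+\beta_n(1))$, we conclude, uniformly in $n$, that
$$\text{for }j\ge1,\ \text{the coefficient of }\ell^j\text{ in }\log[u,\varphi_z]\text{ is }O\big(\delta^{-C}(n+|z|)\big).\tag6$$

*The connection formula.* For $\ell>0$ and $n\ge0$,
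$$\varphi_z=\Gamma(1+z)\,2^z\ell^{-1/2-z}\sqrt{\sin\ell x}\;\mathsf P^{-z}_{-1/2+i\nu/\ell}(\cos\ell x).$$
The Wronskian formula for Ferrers functions [DL, §14.2(iv)] reads
$$[\varphi_z(T-x),\varphi_z(x)]=\frac{2\,\Gamma(1+z)^2(2/\ell)^{2z}}{\Gamma(\frac12+z+i\nu/\ell)\,\Gamma(\frac12+z-i\nu/\ell)}.\tag7$$

For $n\ge1$, expand $\varphi_z$ in the basis $u,\tilde u$ and use §2. We find that $q^n$ times the left side of (7) equals $[u,\varphi_z]^2/\omega_n+O(q^{2n})$. Stirling's series now gives an identity of formal series in $\ell$:
$$\frac{[u,\varphi_z]^2}{\omega_n}=\frac{\Gamma(1+z)^2}\pi\Big(\frac2\nu\Big)^{2z}\exp\sum_{j\ge1}\frac{(-1)^jB_{2j+1}(\frac12+z)}{j(2j+1)}\Big(\frac\ell\nu\Big)^{2j}.\tag8$$
The Bernoulli polynomials $B_{2j+1}(\frac12+z)$ are **odd** in $z$.

Fix $n$. At $\ell=0$, the power series of $\varphi_z(1)$ shows that it is bounded for $\operatorname{Re}z>0$. The function $(\nu/2)^{2z}\Gamma(1+z)^{-2}$ is negligible. By (6) and (8), so are all the Taylor coefficients of $\omega_n$.

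Finally, $\varphi_{\pm z}(e^{i\pi}x)=ie^{\pm i\pi z}\varphi_{\pm z}(x)$. So $\tilde u-ie^{-i\pi z}u$ is a multiple of $\varphi_z$. Taking its Wronskian with $u$ gives
$$v_n=ie^{-i\pi z}+\frac{\omega_n}{\mu_n+\beta_n(1)} .$$
Since $e^{-i\pi z}$ is negligible, (c) follows.

**§4. The sum over the modes: proof of (d).** By (b) and Cauchy's estimates on $|\lambda|<c_0n$, the $n$-th term of $\tau$ is $O(n^{-3})$ for $n>2|\lambda|/c_0$. The same factor $n^{-3}$ is gained in its decomposition (1) and in its Taylor coefficients. Thus $\tau$ is lateral. We consider three kinds of coefficients.

A coefficient involving a positive power of $q$ comes from finitely many $v_n$, so it is negligible.

The constant coefficient is $4\sum_n\mathcal D\log k^0(1)$. Each $k^0(1)$ is entire of order $1/2$ in $\lambda$, with positive zeros. So this coefficient is a convergent sum $4\sum_\xi(\xi-\lambda)^{-3}$ over positive numbers $\xi$. By (5) it is $\delta^{-3}o(1)$.

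For the coefficient of $\ell^j$ with $j\ge1$, the terms with $n>2|\lambda|/c_0$ contribute $O(|z|^{-4})$. For the other terms use (8). By Cauchy's estimates, applying $\mathcal D$ to (6) multiplies the bound by $O(\delta^{-3}|z|^{-6})$. Summing over $n=O(|z|^2)$, the factors $[u,\varphi_z]$ contribute $O(\delta^{-C}|z|^{-2})$.

The exponential in (8) contributes only when $j$ is even. It then gives a constant times $\mathcal DB_{j+1}(\frac12+z)\sum n^{-j}$. Extending this sum to all $n\ge1$ changes the result by $o(1)$. Since $\partial_\lambda=-(2z)^{-1}\partial_z$ preserves parity, we obtain an odd polynomial plus $o(1)$. This proves Theorem II1. ∎

**§5. The mode $n=0$.** Let $2z\notin\mathbb Z$. By scaling and (7),
$$\varphi_z(T-x)=a(z)\ell^{-2z}\varphi_{-z}(x)+b(z)\varphi_z(x),\qquad a(z)=\frac{4^z\,\Gamma(1+z)^2}{z\,\Gamma(\frac12+z)^2},$$
with $b$ independent of $\ell$. The even and odd solutions are
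$$e^\pm=\varphi_{-z}+c_\pm(z)\ell^{2z}\varphi_z,\qquad c_\pm=(b\pm1)/a.$$
Neither $c_\pm$ vanishes, since (7) at $-z$ shows that $\varphi_{-z}$ is neither even nor odd. Put $\mu_0=-\varphi_{-z}'(1)/\varphi_{-z}(1)$. As $[\varphi_{-z},\varphi_z]=2z$, we obtain
$$d_0=\mathrm{const}\cdot\frac{a(z)}z\,\ell^{-2z}e^+(1)e^-(1),\qquad (M_0^\pm-\mu_0)\,e^\pm(1)=-\frac{2z\,c_\pm\ell^{2z}}{\varphi_{-z}(1)}.\tag9$$

Write $-\varphi_{-z}'/\varphi_{-z}=\sum\rho_j\ell^{2j}x^{2j-1}$ and $V=\sum V_j\ell^{2j}x^{2j-2}$. The Riccati equation gives $\rho_0=z-\frac12$ and
$$2(z-j)\rho_j+\sum_{0<i<j}\rho_i\rho_{j-i}=-\lambda V_j .$$
Each $\rho_j$ is therefore rational in $z$ and $O(|z|)$. So $\mu_0$ satisfies the bound in II1(c). Also, the function
$$\tau_0(z;\ell)=\mathcal D\log\big(\varphi_{-z}(1)^2a(z)/z\big)$$
is holomorphic in $\ell$ near $0$, with Taylor coefficients in $\mathcal P$.

## III. Gluing and principal theorem 2

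**Theorem III1 (principal theorem 2).** *Let $X_m$ be closed hyperbolic surfaces of genus $g$. There exist*

- *a test sequence $p_m$ with real $t$-coordinates $\ell_1,\dots,\ell_r$, where $r\ge0$;*
- *a set $\Omega\subset\mathbb C$ with closed discrete complement;*
- *a function $F\in\mathcal Q(\Omega)$ whose Taylor coefficients belong to $\mathcal P$;*
- *a $2r\times2r$ matrix $S$ over $\mathcal Q(\Omega)$ with $\det S(\cdot;0)\not\equiv0$,*

*such that on each compact subset of $\Omega$, for almost all $m$,*
$$\Theta_{X_m}=F(z;p_m)+\mathcal D\log E_m+\tfrac12L_m\,\mathcal Dz .\tag{10}$$
*Here $L_m=4\sum_i\log(1/\ell_i)$ and*
$$E_m=\det\big(I+S(z;p_m)\operatorname{diag}(\ell_1^{2z},\ell_1^{2z},\dots,\ell_r^{2z},\ell_r^{2z})\big).$$

**§1. The operator on the thick part.** By Lemma VA1, $X_m$ consists of $r$ collars, with lengths $\ell_i\to0$, glued to a fixed compact surface $Y$. The metric of $Y$ depends analytically on the $\ell_i$ and on further parameters. The variables $w$ will be these parameters, the gluing twists $\theta_i$ minus their limits, and independent variables $q_i$. At $p_m$ we have $q_i=e^{-2\pi^2/\ell_i}$.

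For $f\in H^1(Y)$, take its two boundary values on the $i$-th collar, in the collar coordinate $y$. Let $f_{i,n}^\pm$ be the Fourier coefficients of their sum and their difference, divided by $\sqrt2$. Define the bilinear form
$$A(z;p)(f,g)=\int_Y(\nabla f\cdot\nabla g-\lambda fg)+\sum_{i,\pm}\Big(\mu_0\,f_{i,0}^\pm g_{i,0}^\pm+\sum_{n\ne0}M_{|n|}^\pm\,f_{i,n}^\pm g_{i,-n}^\pm\Big).$$
The coefficients are evaluated at $(\ell_i,q_i)$, with $M_{|n|}^\pm$ given by (3). We regard $A$ as an operator from $H^1(Y)$ to its dual. The twists enter only through factors $e^{\pm2\pi in\theta_i}$ accompanied by $q_i^{|n|}$, so they may be taken complex.

The family $A(z;0)$ is meromorphic and Fredholm, with poles of finite rank. For $\operatorname{Re}z>0$ and $|z|\ge1$, the number $A(z;0)(f,\bar f)$ equals $\int(|\nabla f|^2-\lambda|f|^2)$ over the limiting cusped surface. Here $f$ is extended to the cusps as the finite-energy solution. By (5),
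$$|A(z;0)(f,\bar f)|\ge c\delta\|f\|_z^2,\qquad \|f\|_z^2=\int_Y|\nabla f|^2+|z|^2|f|^2.\tag{11}$$
By the meromorphic Fredholm theorem, $A(z;0)$ is invertible off a closed discrete set. Define $\Omega$ by removing this set, the set $\frac12\mathbb Z$, and the points above $Z_0$.

With primes denoting $\lambda$-derivatives, set
$$\mathcal D\log\det A=-\tfrac12\operatorname{Tr}\big[2(A^{-1}A')^3-3A^{-1}A'A^{-1}A''+A^{-1}A'''\big],$$
$$F=\mathcal D\log\det A+\sum_i\big(\tau(z;\ell_i,q_i)+\tau_0(z;\ell_i)\big).$$

**§2. Properties of $F$.** We use the trace inequality
$$\sum_n(|n|+|z|)\,|f_{i,n}^\pm|^2\le C\|f\|_z^2\qquad(|z|\ge1).$$
We also use that, by Weyl's law, the form $\int_Yfg$ has singular values $O((j+|z|^2)^{-1})$ in this norm.

By II1(b), $A$ is lateral with values in the bounded operators, locally uniformly in $z$. For $k=1,2,3$, the $k$-th $\lambda$-derivative of $M_n^\pm/\nu$ gains a factor $n^{-k}$. So $\partial_\lambda^kA$ is lateral with values in the Schatten class of exponent $3/k$. Lemma IA1(b) and Hölder's inequality show that $\mathcal D\log\det A$ is lateral. Hence $F\in\mathcal Q(\Omega)$.

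Now let $\operatorname{Re}z>0$ with $|z|$ large, and use the norm $\|\cdot\|_z$. Let $A_\alpha$ be a Taylor coefficient of $A$ that involves no $q_i$. By II1(c), $\|A_\alpha\|=O(\delta^{-C})$. Apply Cauchy's estimates to II1(c) for $n\le2|\lambda|/c_0$, and to II1(b) for larger $n$. They show that $\partial_\lambda^kA_\alpha$ has singular values
$$O\big(\delta^{-C}(j+|z|^2)^{-k}\big).$$
The remaining Taylor coefficients of $A$ have finite rank, and they and their $\lambda$-derivatives are negligible.

Each Taylor coefficient of $A^{-1}$ is a finite sum of products of coefficients of $A$ and of $A(z;0)^{-1}$. The latter is $O(\delta^{-1})$ by (11). Consequently each Taylor coefficient of $\mathcal D\log\det A$ is either $O(\delta^{-C}|z|^{-4})$ or negligible. With Section II, this puts all the Taylor coefficients of $F$ in $\mathcal P$.

**§3. The trace identity.** Let $A^X$ be the form $A(z;p_m)$ with $\mu_0$ replaced by the true values $M_0^\pm$. It is the Schur complement of the form $\int_{X_m}(\nabla f\cdot\nabla g-\lambda fg)$ with respect to $H_0^1$ of the collars. Therefore
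$$\Theta_{X_m}=\mathcal D\log\det A^X+\sum_i\sum_{n\in\mathbb Z}\mathcal D\log d_{|n|}(\ell_i).\tag{12}$$
This is a differentiated form of the gluing formula of [BFK].

To check (12), take $\lambda<0$. Apply Schur's determinant formula on increasing finite-dimensional subspaces adapted to the splitting, and apply $\mathcal D$. The inverses converge strongly, and every term contains three factors of the Hilbert–Schmidt form $\int fg$. So the traces converge. Analytic continuation gives the other values of $z$.

Let $P:H^1(Y)\to\mathbb C^{2r}$ be the map $f\mapsto(f_{i,0}^\pm)$, and put $G=PA^{-1}P^t$. Then $A^X=A+P^tKP$ with $K=\operatorname{diag}(M_0^\pm-\mu_0)$. Hence
$$\mathcal D\log\det A^X=\mathcal D\log\det A+\mathcal D\log\det(I+GK).$$
Multiply the column $(i,\pm)$ of $I+GK$ by $e^\pm(1)/\varphi_{-z}(1)$. By (9), the determinant becomes $E_m$, where
$$S=\Big(\operatorname{diag}\frac{\varphi_z(1)}{\varphi_{-z}(1)}-2z\,G\operatorname{diag}\frac1{\varphi_{-z}(1)^2}\Big)\operatorname{diag}(c_\pm).$$
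This matrix is lateral. Substituting (3) and (9) into (12) gives (10).

Finally, $S(z;0)=(I-2zG)\operatorname{diag}(c_\pm)$, and
$$A(-z;0)=A(z;0)-2zP^tP .$$
So $\det S(z;0)\ne0$ whenever $z$ and $-z$ both lie in $\Omega$. ∎

## IV. Proof of Theorem 0

### A. Elimination of the terms $\ell^{2z}$

Suppose (i) is false. Then there are non-isospectral surfaces $X_m,X_m'$ of genus $g$ with the same eigenvalues in $[0,m]$. The function
$$\Phi_m=\Theta_{X_m}-\Theta_{X_m'}$$
is even in $z$, is not identically zero, and is holomorphic for $|\lambda|<m$.

Apply Theorem III1 to both sequences, marking the objects attached to $X_m'$ with a prime. Merge the two test sequences, and let $\Omega$ be the intersection of the two domains.

**Lemma IVA1.** *The difference $L_m-L_m'$ is bounded. On each compact subset of $\Omega$, $E_m=E_m'$ for almost all $m$.*

**Proof.** Expanding in principal minors writes $E_m$ as a sum of the type in Lemma IB3. Its extreme terms are $1$ and $e^{-L_mz}\det S$. All its other exponents lie in $[l_m,L_m-l_m]$. Here $l_m\to\infty$ is the least of the numbers $2\log(1/\ell_i)$ and $2\log(1/\ell_i')$. The same description holds for $E_m'$. If $r=r'=0$ there is nothing to prove.

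Choose $z_0\in\Omega$ on the imaginary axis with $\det S(z_0;0)\det S'(z_0;0)\ne0$. Choose it also outside the exceptional sets of Lemma IB3 for $E_m$, $E_m'$ and $E_m-E_m'$. Take a small rectangle centred at $z_0$ whose vertical sides have allowed abscissae. Move its horizontal sides slightly, depending on $m$, to avoid isolated zeros. Its height $H_m$ tends to a positive limit.

On the right side $E_m\to1$. On the left side the term $e^{-L_mz}\det S$ dominates. By Lemma IB3(a) and the argument principle, $E_m$ has
$$H_mL_m/2\pi+O(1)\tag{13}$$
zeros in the rectangle. The same holds for $E_m'$, with $L_m'$.

By (10), $\mathcal D\log(E_m/E_m')$ is holomorphic in the rectangle. So $E_m$ and $E_m'$ have the same zeros there, with multiplicities. This gives $L_m-L_m'=O(1)$.

The difference $E_m-E_m'$ vanishes at all these zeros, to at least the same order. But its constant term has cancelled, so its exponents lie in $[l_m,L_m+O(1)]$. If it did not vanish identically, Lemma IB3 would allow it at most
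$$H_m(L_m-l_m)/2\pi+O(1)$$
zeros. Since $l_m\to\infty$, this contradicts (13). ∎

### B. Proof of (i)

By Lemma IVA1 and (10),
$$\Phi_m=F(z;p_m)-F'(z;p_m')+\tfrac12(L_m-L_m')\,\mathcal Dz .$$
Treat $L_m-L_m'$, minus its limit, as one more variable $w$. The right side is then the value along a test sequence of an element of $\mathcal Q(\Omega)$. Its Taylor coefficients lie in $\mathcal P$, because $\mathcal Dz$ is a multiple of $z^{-5}$.

Since $\Phi_m\not\equiv0$, the finiteness lemma gives numbers $\kappa_m$ such that
$$\Phi_m/\kappa_m\to\psi,\qquad \psi\in\mathcal P,\quad\psi\not\equiv0,$$
locally uniformly on $\Omega$.

The set $\Omega$ contains arbitrarily large circles centred at $0$. Inside each of them, $\Phi_m$ is holomorphic and even for large $m$. By the maximum principle, $\psi$ extends to an even entire function. This contradicts Lemma IB4 and proves (i). ∎

### C. Proof of (ii)

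Let $X$ have systole at least $\varepsilon$, with $\varepsilon\le1/2$. Selberg's trace formula gives
$$\sum_je^{-\lambda_j}\le Cg+C\sum_\gamma\sum_{k\ge1}\frac{\ell_\gamma\,e^{-k^2\ell_\gamma^2/4}}{\sinh(k\ell_\gamma/2)},$$
where $\gamma$ runs over the primitive closed geodesics.

At most $3g-3$ of them have length at most $2\operatorname{arcsinh}1$. Each of these contributes $O(\log(1/\varepsilon))$. Apart from their iterates, there are at most $(g-1)e^{R+6}$ closed geodesics of length at most $R$ [Bu, Lemma 6.6.4]. These contribute $O(g)$.

Hence $X$ has $O(ge^{\Lambda(g)}\log(1/\varepsilon))$ eigenvalues in $[0,\Lambda(g)]$. The upper bound now follows from (i). The lower bound is Theorem VB1 with $\ell=\varepsilon$. ∎

## Appendix V

### A. Analytic families of thick parts

The following is standard (compare [W]). We recall the construction.

**Lemma VA1.** *Let $X_m$ be closed hyperbolic surfaces of genus $g$. There is a compact surface $Y$, possibly disconnected, with $2r$ parametrized boundary circles. It carries metrics $g_{\ell,w}$ that depend real-analytically, in the uniform norm, on $(\ell,w)$ near $0$, and have the following property. For almost all $m$, the surface $X_m$ is obtained from $(Y,g_{\ell(m),w(m)})$ by attaching, with twists, collars of lengths $\ell_i(m)$. Moreover $(\ell(m),w(m))\to0$.*

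**Proof.** By Bers' theorem we may use a fixed type of pants decomposition, with convergent lengths and twist angles. Let $\ell_1,\dots,\ell_r$ be the lengths that tend to $0$. Let $w$ be the lengths and twists of the other curves, minus their limits. Let $Y$ be the limiting surface with its cusps cut off at $x=1$.

The holonomy of a pair of pants can be chosen analytic in its three boundary traces, including at parabolic values. So the holonomy of each component of $Y$ is analytic in $(\ell,w)$.

Near a boundary circle use the developing map
$$y+ix\mapsto\frac2\ell\tanh\frac{\ell(y+ix)}2 .$$
It is analytic in $\ell$ at $0$ and induces the metric $V(dx^2+dy^2)$. Its holonomy is conjugate to the peripheral holonomy by an analytic family of isometries. Indeed, near a parabolic element the trace is a submersion whose fibres are locally conjugacy classes.

On discs covering the rest of $Y$, keep the developing maps of the limiting surface. Average these local sections of the flat bundle of hyperbolic planes with a fixed partition of unity, in the hyperboloid model. For small parameters this gives equivariant immersions, analytic in $(\ell,w)$. Let $g_{\ell,w}$ be the induced metric.

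For $\ell_i>0$, attaching the cylinders $\{1\le x<T\}$ gives a complete surface with the prescribed holonomy. This identifies $(Y,g_{\ell(m),w(m)})$ with the complement of the collars in $X_m$. ∎

### B. Surfaces with many common eigenvalues

We compare two double covers of one orbifold. Their common spectrum accumulates at $1/4$, while their remaining spectra stay away from it.

**Theorem VB1.** *Let $g\ge2$ and $0<\ell\le1$. There are two non-isospectral surfaces of genus $g$ and systole $\ell$ with the same eigenvalues in $[0,3/4]$. The number of these eigenvalues is at least $(g-1)\lfloor\pi^{-1}\log(1/\ell)\rfloor$.*

**Proof.** Let $P$ be the pair of pants with boundary lengths $a,a,\ell$, where $\sinh(a/2)=1$. It has two commuting reflections. One fixes the seams, and the other exchanges the two boundaries of length $a$. Their product $\iota$ turns the third boundary by half a turn. The quotient of $P$ by the two reflections is a right-angled pentagon $R$.

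Arrange $2g-2$ copies of $P$ in a cycle. Glue consecutive copies by the identity, alternately along the two boundaries of length $a$ and along the boundary of length $\ell$. This gives an orientable surface $X$ of genus $g$. Define $X'$ by using $\iota$ instead of the identity at one curve of length $\ell$. By the collar lemma both surfaces have systole $\ell$. The two reflections act on both, and the $\iota$-even spectra of $X$ and $X'$ coincide.

*The odd spectra lie above $0.9$.* An $\iota$-odd function on $P$ is the sum of two functions, each odd under one reflection and even under the other. They are orthogonal both in $L^2$ and in energy. One vanishes on the side of $R$ lying in a seam from an $a$-boundary to the $\ell$-boundary. The other vanishes on the side lying in the axis of the second reflection.

Let $s$ be half the length of the seam between the two $a$-boundaries. The pentagon formula gives $\sinh s=\cosh(\ell/4)$. The greatest distance $D$ from a point of $R$ to one of the two sides above is attained at a vertex. For the two sides it satisfies, respectively,
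$$\sinh D=\sinh(a/2)\cosh s\qquad\text{and}\qquad\sinh D=\sinh s\cosh(a/2).$$
In both cases $\sinh D<1.5$, so $D<1.2$.

In Fermi coordinates along the relevant side, the metric is $d\rho^2+\cosh^2\!\rho\,dt^2$. The pentagon is a union of perpendicular segments of length at most $D$. The one-dimensional Poincaré inequality bounds the Rayleigh quotient below by
$$\frac{(\pi/2D)^2}{\cosh D}>0.9 .$$
Hence $X$ and $X'$ have the same eigenvalues in $[0,3/4]$.

*The odd spectra differ.* For each of the two odd symmetry types, functions on $X$ or $X'$ correspond to functions on a cyclic chain of $2g-2$ pentagons. The conditions on the free sides are the same for both surfaces. The functions are periodic around the chain for $X$, and antiperiodic for $X'$.

Let $f$ be a lowest real antiperiodic eigenfunction. Then $|f|$ is periodic and has the same Rayleigh quotient. It vanishes at an interior point of the chain, so it is not the positive periodic ground state. The lowest odd eigenvalue of $X'$ is therefore strictly larger than that of $X$. The surfaces are not isospectral.

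*There are many low eigenvalues.* The $g-1$ curves of length $\ell$ have disjoint neighbourhoods $|\rho|\le\log(1/\ell)$, with metric $d\rho^2+\ell^2\cosh^2\!\rho\,dy^2$. For $f=h(\rho)/\sqrt{\cosh\rho}$ with compact support there, the Rayleigh quotient is
$$\frac{\int h'^2+\frac14(1+\cosh^{-2}\rho)\,h^2}{\int h^2}.$$
Take for $h$ one arch of a sine on an interval of length $2\pi$. The quotient is then at most $3/4$. There are $(g-1)\lfloor\pi^{-1}\log(1/\ell)\rfloor$ such functions with essentially disjoint supports. The min–max principle concludes the proof. ∎
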